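\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\bB}{\mathbf B}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bX}{\mathbf X}
\newcommand{\bE}{\mathbf e}
\newcommand{\bw}{\mathbf w}
\newcommand{\bom}{\boldsymbol\omega}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
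\newcommand{\cX}{\mathcal X}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1.}}

\begin{document}

\title[Wellposedness and blow-up for Hall and electron MHD]{Wellposedness and stable blow-up without symmetry for the Hall and electron magnetohydrodynamic equations without resistivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Without resistivity, the Hall- and electron-MHD equations are ill-posed near linearly degenerate magnetic fields, and their known finite time singularities rely on a symmetry. Jeong and Oh asked whether blow-up can take place in a regime where the equations are locally well-posed outside symmetry. We show that it can.

We prove local wellposedness in $H^\infty(\R^3)$, for electron-MHD and for viscous or inviscid Hall-MHD, on a class of magnetic fields that is invariant under volume-preserving deformations. The class contains compactly supported flux tubes of every knot type. We then prove that a thin flux tube around any closed curve develops a singularity in finite time, and that this persists under small deformations of the tube. For Hall-MHD the tube is taken to be small, with nearly uniform field strength. For electron-MHD we also obtain wellposedness and blow-up for all small compactly supported perturbations of a nonvanishing helical field, with no condition on their field lines.
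\end{abstract}

\maketitle

\section{Introduction}

The incompressible Hall-MHD system without resistivity, introduced by Lighthill \cite{Lig}, governs the velocity $\bu$ and the magnetic field $\bB$ of a plasma in which the electrons drift relative to the ions. On $\R^3$, with current $\bJ=\nb\times\bB$ and viscosity $\nu\ge0$, it reads
\begin{equation}\tag{Hall-MHD}\label{hall}
\left\{\begin{aligned}
&\rd_t\bu+\bu\cdot\nb\bu+\nb\mathbf p-\nu\Delta\bu=\bJ\times\bB,\\
&\rd_t\bB-\nb\times(\bu\times\bB)+\nb\times(\bJ\times\bB)=0,\\
&\nb\cdot\bu=\nb\cdot\bB=0.
\end{aligned}\right.
\end{equation}
When the ions are at rest, one obtains the electron-MHD system
\begin{equation}\tag{E-MHD}\label{emhd}
\rd_t\bB+\nb\times(\bJ\times\bB)=0,\qquad\nb\cdot\bB=0.
\end{equation}

The Hall term $\nb\times(\bJ\times\bB)$ costs one derivative in the energy method. Resistivity makes up for this loss \cite{CDL,CWW}. In its absence, three things are known. First, axisymmetric azimuthal fields form shocks, as shown by Chae and Weng \cite{CW}, and the ideal system is well-posed within that symmetry class \cite{JKL}. Second, Jeong and Oh \cite{JO1,JO3} proved that both systems are ill-posed in every high Sobolev space near the zero field, and near symmetric fields with a simple zero. Third, they proved in \cite{JO2} that \eqref{emhd} is locally well-posed for fields that are nonvanishing, nontrapping and asymptotically uniform. No singularity is known in that class.

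The known singular solutions therefore sit next to ill-posed data. In \cite[Section~1.8]{JO1}, Jeong and Oh posed the problem of finding a regime that has both local wellposedness outside symmetry and the finite time blow-up of Chae--Weng. This paper provides such a regime. Theorem~\ref{A} establishes wellposedness for a class of fields that may be compactly supported. Theorem~\ref{B} establishes blow-up by an argument that uses no symmetry. Together they give stable singularity formation from $C_c^\infty$ data (Corollary~\ref{C}). Theorem~\ref{D} gives a second regime, of infinite energy, in which the perturbations are unconstrained.

\subsection{Basic properties of \eqref{hall} and \eqref{emhd}}
We regard \eqref{emhd} as the case $\bu=0$, with the first equation of \eqref{hall} omitted.

\subsubsection*{Energy}
The quantity $\|\bu\|_{L^2}^2+\|\bB\|_{L^2}^2$ is nonincreasing, and it is conserved for \eqref{emhd}. The difference $(u,b)$ of two solutions $(\bu_1,\bB_1)$ and $(\bu_2,\bB_2)$ obeys
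\begin{equation}\label{diff}
\frac{d}{dt}\|(u,b)\|_{L^2}^2\lesssim\big(\|\nb\bu_2\|_{L^\infty}+\|\nb\bB_2\|_{W^{1,\infty}}\big)\|(u,b)\|_{L^2}^2 .
\end{equation}
Indeed, the term $\nb\times((\nb\times b)\times\bB_1)$ is orthogonal to $b$, and the remaining terms are treated as for ideal MHD.

\subsubsection*{Frozen-in law}
Let $\bv=\bu-\bJ$ be the electron velocity and $\Phi(t)$ its flow, which preserves volume. Since $\rd_t\bB=\nb\times(\bv\times\bB)$, we have
\begin{equation}\label{frozen}
\bB(t)=\Phi(t)_*\bB_0:=(D\Phi\,\bB_0)\circ\Phi^{-1}.
\end{equation}
So a solution stays among the volume-preserving deformations of its initial field. It is natural to study the Cauchy problem on classes of fields that are closed under such deformations.

\subsection{Wellposedness result}
We call a function \emph{uniformly smooth} if it is bounded together with all its derivatives.

\begin{definition}\label{adm}
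A divergence-free field $\bB_0$ is \emph{admissible} if there are a function $\Pi$, vector fields $K,Y$ and a Riemannian metric $h$ on $\R^3$, with $\Pi,K,Y,h,h^{-1}$ uniformly smooth, such that
\begin{enumerate}
\item[(A1)] $\bB_0=\Pi K$ and $K\cdot\nb\Pi=0$;
\item[(A2)] $|\nb\Pi|\le C_\Pi|\Pi|^{3/4}$ for some constant $C_\Pi$;
\item[(A3)] $\cL_Kh^{-1}=K\otimes Y+Y\otimes K$ wherever $\Pi\ne0$, where $\cL$ is the Lie derivative.
\end{enumerate}
\end{definition}

Condition (A3) says that the flow of $K$ preserves the $h$-distance between neighboring field lines. A direct computation shows that
\begin{equation}\label{timechange}
\text{if }\cL_kh=0\text{ and }\mu>0,\text{ then }K=\mu k\text{ satisfies (A3) with }Y=-\nb^h\log\mu .
\end{equation}
Condition (A2) excludes the simple zeros of \cite{JO1}. It holds for $\Pi=f^n$ whenever $n\ge4$ and $f$ is uniformly smooth. Here are some admissible fields.

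\begin{enumerate}
\item[(a)] \emph{Azimuthal fields.} Take $\bB_0=f^n\rd_\theta$ with $n\ge4$ and $f\in C_c^\infty(\R^3)$ axisymmetric. Here $h$ is Euclidean, $Y=0$, and $K$ is $\rd_\theta$ cut off outside $\supp f$.
\item[(b)] \emph{Flux tubes.} Let $\gamma(s)$ be a smooth embedded closed curve parametrized by arclength. Let $n_1,n_2$ be a smooth periodic orthonormal frame of its normal bundle. Near $\gamma$, use the coordinates $(s,a)\mapsto\gamma(s)+a_1n_1+a_2n_2$, with Jacobian $\mathcal J=1+O(|a|)$. For $f\in C_c^\infty(\R^2)$ supported close to $0$, the field
\begin{equation}\label{tube}
\bB_0=f(a)^4\mathcal J^{-1}\rd_s
\end{equation}
is divergence-free. It is admissible by \eqref{timechange}, with $\Pi=f^4$ and $h=ds^2+|da|^2$ near $\gamma$.
\item[(c)] \emph{Deformations.} If $\bB_0$ is admissible, so is $\phi_*\bB_0$ for every volume-preserving diffeomorphism $\phi$ with $D\phi$ uniformly smooth. One pushes forward $\Pi,K,Y$ and $h$.
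\end{enumerate}

In the main case, the solutions have finite energy and we set $\bar\bB=0$. For \eqref{emhd} we also allow a background $\bar\bB$, which may be any uniformly smooth solution on $[0,\bar T]\times\R^3$. All time intervals are then understood to lie in $[0,\bar T]$. The \emph{size of order $m$} of the data is the sum of $\nu$, $C_\Pi$, the $C^m$ norms of $\Pi,K,Y,h,h^{-1},\bar\bB$, and the $H^m$ norm of $(\bu_0,\bB_0-\bar\bB(0))$.

\begin{maintheorem}[Local wellposedness]\label{A}
There is an absolute integer $s_0$ for which the following holds for \eqref{hall} with $\nu\ge0$ and for \eqref{emhd}. Let $\bB_0$ be admissible, $\nb\cdot\bu_0=0$ and $(\bu_0,\bB_0-\bar\bB(0))\in H^\infty$.
\begin{enumerate}
\item There is a unique solution with $(\bu,\bB-\bar\bB)\in C([0,T];H^\infty)$, where $T>0$ depends only on the size of order $s_0$. The field $\bB(t)$ is admissible for every $t$.
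\item On any family of such data whose sizes of each order are bounded, the solution map is continuous from $H^\infty$ to $C([0,T];H^\infty)$.
\item The solution can be continued for as long as $\|(\bu,\bB-\bar\bB)(t)\|_{H^{s_0+5}}$ stays bounded.
\end{enumerate}
\end{maintheorem}

\subsection{Blow-up results}
Fix a smooth embedded closed curve $\gamma$, and let $N_\sigma$ be its open $\sigma$-neighborhood. Near $\gamma$, let $s$ be the arclength parameter of the nearest point of $\gamma$. Fix $\bE\in C_c^\infty(\R^3;\R^3)$ equal to $\nb s$ near $\gamma$. On $\gamma$, this is the unit tangent.

\begin{maintheorem}[Blow-up of thin flux tubes]\label{B}
There are $\delta,\sigma_0,C>0$, depending only on $\gamma$, with the following property. Let $0<\sigma\le\sigma_0$, and let $\bB_0\ne0$ be divergence-free and supported in $N_\sigma$.
\begin{enumerate}
\item Suppose that some $\Pi\in C^1_c(N_\sigma)$ satisfies
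\[
\bB_0\cdot\nb\Pi=0,\qquad\|\bB_0-\Pi\bE\|_{L^2}<\delta\|\Pi\|_{L^2}.
\]
If $\bB\in C([0,T];H^4)$ solves \eqref{emhd} with data $\bB_0$, then $T\le C\sigma^2/\|\bB_0\|_{L^2}$.
\item Suppose that
\[
\|\bB_0-\mathbf 1_{N_\sigma}\bE\|_{L^2}+\|\bu_0\|_{L^2}<\delta\sigma .
\]
Let $\nu\ge0$, $A>0$ and $0<\ell\le\sigma^9$. If $(\bu,\bB)\in C([0,T];H^4)$ solves \eqref{hall} with data $A(\bu_0,\bB_0)(\cdot/\ell)$, then $T\le C\sigma\ell^2/A$.
\end{enumerate}
\end{maintheorem}

For the field \eqref{tube}, we have $\mathcal J^{-1}\rd_s=\bE+O(\sigma)$ on $N_\sigma$. So for small $\sigma$, the hypothesis of (1) holds for every nonzero $f\in C_c^\infty(\{|a|<\sigma\})$. That of (2) holds if $0\le f\le1$, $f=1$ on a large enough part of this disc, and $\bu_0$ is small in $L^2$. Both hypotheses survive $C^1$-small deformations. Theorems~\ref{A} and \ref{B} therefore yield the following.

\begin{maincorollary}[Stable blow-up in a well-posed regime]\label{C}
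Consider either system and any knot type. There is an admissible flux tube $\bB_0\in C_c^\infty(\R^3)$ of that knot type, as small as we like in any given $H^m$, with the following property. Let $\phi$ be any volume-preserving diffeomorphism with $\phi-\id\in C_c^\infty$ small in $C^1$. For \eqref{hall}, let $\bu_0\in H^\infty$ be any divergence-free field that is small in $L^2$. Then Theorem~\ref{A} applies to $(\bu_0,\phi_*\bB_0)$, the lifespan $T^*$ of the solution is finite, and
\[
\sup_{t<T^*}\|(\bu,\bB)(t)\|_{H^{s_0+5}}=\infty .
\]
\end{maincorollary}

When $\gamma$ is a circle, \eqref{tube} gives azimuthal fields of the kind studied by Chae and Weng. The corollary then says that their blow-up persists under deformations with no symmetry.

The perturbations in Corollary~\ref{C} preserve the topology of the field lines. This restriction can be dropped if infinite energy is allowed. Use cylindrical coordinates $(r,\theta,z)$, and fix $\chi\in C_c^\infty((1,2))$ with $0\le\chi\le\max\chi=\frac1{10}$. Define
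\begin{equation}\label{helix}
\bar\bB=\bar\Pi\,(\rd_\theta+\rd_z),\qquad\rd_t\bar\Pi=2\bar\Pi\,\rd_z\bar\Pi,\qquad\bar\Pi(0)=(1+r^2)^{-1/2}+\chi(r)\sin(z-\theta).
\end{equation}
This is a nowhere vanishing solution of \eqref{emhd}, uniformly smooth on $[0,\bar T]$ for each $\bar T<5$.

\begin{maintheorem}[Unconstrained perturbations of a helical field]\label{D}
Let $b_0\in C_c^\infty(\R^3)$ be any divergence-free field such that $\bB_0=\bar\bB(0)+b_0$ has positive $z$-component. Then $\bB_0$ is admissible, and its sizes stay bounded along sequences that converge in $C_c^\infty$ to such a $b_0$. The solution of \eqref{emhd} given by Theorem~\ref{A} has lifespan $T^*\le5$, and
\[
\sup_{t<T^*}\big(\|(\bB-\bar\bB)(t)\|_{H^{s_0+5}}+\|\nb\bB(t)\|_{L^\infty}\big)=\infty .
\]
\end{maintheorem}

\subsection{Main ideas}

\subsubsection*{Frequency growth near a flat zero}
High frequency waves follow the bicharacteristics of $p=(\bB\cdot\xi)|\xi|$. Suppose that $\bB=\Pi K$ with $K$ a Euclidean Killing field. Then $p$ and $m=K\cdot\xi$ are conserved, and $|\frac d{dt}|\xi||\le|m||\nb\Pi||\xi|$. At a simple zero of $\Pi$, this allows the growth $e^{c|m|t}$ found in \cite{JO1}. Under (A2), the right-hand side is $O(|m|^{1/4}|p|^{3/4}|\xi|^{1/4})$. So the frequency stays polynomially bounded in terms of its initial value. This suggests $C^\infty$ estimates with a loss proportional to the number of derivatives.

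\subsubsection*{Weighted estimates in the frame of the electrons}
In Lagrangian coordinates the magnetic field is the fixed field $\bB_0$, and the unknown enters through a metric. We commute the linearized equation with $\rd_t$ and $\rho\nb$, where $\rho\approx|\Pi|^{1/4}$. By (A3), the dangerous commutators either cancel or contain a derivative along $\bB_0$. The latter are recovered from time derivatives by a div-curl estimate. Removing the weights costs a factor $3/2$ in the number of derivatives. Since $3/2<2$, a Nash--Moser iteration converges.

\subsubsection*{Tension against a fixed boundary}
For \eqref{emhd}, the electrons are at rest outside the support of a smooth field, so the support cannot move. The conserved quantities then force the field to stay nearly tangent to the tube. But a closed tube is under tension, and nothing at its boundary balances this force. As a result, a certain moment of $\bB$ grows linearly in time, although the energy bounds it. For \eqref{hall} at small scales, the ions are too slow to relieve the tension.

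\subsection{Discussions}

\subsubsection*{Earlier wellposedness results}
In \cite[Section~1.6]{JO1}, Jeong and Oh announce linear wellposedness around stationary fields that satisfy a ``no-orthogonal-deformation'' condition and a bound that amounts to $|\nb\Pi|\lesssim|\Pi|$ in example (a). Condition (A3) is their condition for an auxiliary metric, which the flow carries along. Condition (A2) weakens their bound enough to allow compact support. The nonlinear theorem of \cite{JO2} is based on local smoothing and needs far less regularity than ours. The flux tubes \eqref{tube} violate each of its three hypotheses. To our knowledge, Theorem~\ref{A} is the first local existence theorem for either system that covers finite energy magnetic fields without symmetry. For a one-dimensional degenerate dispersive equation, solutions with compactly supported data were constructed in \cite{GHM}.

\subsubsection*{Earlier blow-up results}
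The results of \cite{CW,JKL} follow characteristics of a Burgers-type equation, which is available only under symmetry. The corresponding reduction for helical fields, used in \eqref{helix}, is due to Ruban \cite{Rub}. Blow-up with an external force is studied in \cite{Dai}. Our moment identity is a dynamical form of the magnetic virial theorem \cite{CF}. Combining a virial identity with control of the support is a familiar idea for compressible fluids \cite{Sid,MUK}.

\subsubsection*{Sources of the method}
Using time derivatives and div-curl estimates in Lagrangian coordinates is an idea from free boundary problems \cite{Lin,CS}. Nash--Moser theorems with a proportional loss go back to {\L}ojasiewicz and Zehnder \cite{LZ}. The treatment of quadratic errors follows Hamilton \cite{Ham}.

\subsubsection*{Scope of the results}
The compactly supported admissible fields do not form an open subset of a Sobolev space. Some restriction is to be expected, because the ill-posed data of \cite{JO3} can be placed where the field vanishes. We do not claim that the exponent $3/4$ is optimal. Theorem~\ref{B} does not describe the singularity. In Theorem~\ref{D}, the bound on the lifespan is inherited from the background.

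\subsection{Notation and conventions}
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\R^3)$, and $\mathbb P$ for the Leray projection. Repeated indices are summed, and $x_+=\max(x,0)$. We set $\cD=\bB_0\cdot\nb$. In an expression such as $\cD\nb^kb$, the operator $\cD$ acts on each component of $\nb^kb$.

\subsection{Organization of the paper}
Section~\ref{s2} derives the Lagrangian equations and their linearization. Section~\ref{s3} proves the weighted estimates. Theorem~\ref{A} is proved in Section~\ref{s4}, and Theorems~\ref{B} and \ref{D} in Section~\ref{s5}. Appendix~\ref{app} contains the iteration scheme.

\section{The Lagrangian reduction and the linearized equations}\label{s2}

We write Sections~\ref{s2}--\ref{s4} for \eqref{hall}. For \eqref{emhd}, delete $\bu$, $U$, $u$, $q$ and the equations for them.

\subsection{The Lagrangian equations}
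Let $\Phi(t,\cdot)$ be a smooth map with $|D\Phi-I|\le\frac12$, so that it is a diffeomorphism of $\R^3$. We do not assume that it preserves volume. Put
\[
F=D\Phi,\qquad\kappa=(\det F)^{-1},\qquad G=\kappa F^\top F .
\]
The pull-backs of a vector field $\bX$ as a $2$-form and as a $1$-form are
\[
\bX^{[2]}=\kappa^{-1}F^{-1}(\bX\circ\Phi),\qquad\bX^{[1]}=F^\top(\bX\circ\Phi)=G\bX^{[2]}.
\]
The first preserves divergence-free fields and the second preserves gradients. Moreover,
\begin{equation}\label{pull}
(\nb\times\bX)^{[2]}=\nb\times\bX^{[1]},\qquad(\bX\times\mathbf Y)^{[1]}=\kappa\,\bX^{[2]}\times\mathbf Y^{[2]}.
\end{equation}
Suppose that $\Phi$ and $\bX$ depend on a parameter $\lambda$, with $\rd_\lambda\Phi=\zeta\circ\Phi$. Cartan's formula gives
\begin{equation}\label{cartan}
\begin{aligned}
\rd_\lambda(\bX^{[1]})&=\big(\rd_\lambda\bX+(\nb\times\bX)\times\zeta+\nb(\bX\cdot\zeta)\big)^{[1]},\\
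\rd_\lambda(\bX^{[2]})&=\big(\rd_\lambda\bX+\nb\times(\bX\times\zeta)\big)^{[2]}\qquad\text{if }\nb\cdot\bX=0 .
\end{aligned}
\end{equation}

Our unknowns are $\Phi$ and a divergence-free field $U$. Define $\bB,\bu,\bv$ by
\[
\bB^{[2]}=\bB_0,\qquad\bu^{[2]}=U,\qquad\bv\circ\Phi=\rd_t\Phi .
\]
Then $\bB$ and $\bu$ are divergence-free, and $\rd_t\bB=\nb\times(\bv\times\bB)$ by \eqref{cartan}. With $\bom=\nb\times\bu$, set
\[
\mathbf R_1=\bv-\bu+\bJ,\qquad\mathbf R_2=\rd_t\bu+\bom\times\bu-\bJ\times\bB+\nu\nb\times\bom .
\]
The pair $(\bu,\bB)$ solves \eqref{hall} if $\mathbf R_1=0$ and $\mathbf R_2$ is a gradient. So we must solve $\cF(\Phi,U)=0$, where $\cF_1=\mathbf R_1\circ\Phi$ and $\cF_2=\mathbb P(\mathbf R_2^{[1]})$. Write
\[
J=\nb\times(G\bB_0),\qquad\Omega=\nb\times(GU),\qquad\cV=G\,\nb\times\big(G\,\nb\times(G\,\cdot)\big).
\]
By \eqref{pull} and \eqref{cartan},
\begin{equation}\label{F}
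\begin{aligned}
\cF_1&=\rd_t\Phi-\kappa F(U-J),\\
\cF_2&=\mathbb P\big[\rd_t(GU)-\Omega\times F^{-1}\rd_t\Phi+\kappa\,\Omega\times U-\kappa J\times\bB_0+\nu\cV U\big].
\end{aligned}
\end{equation}
Apart from $\mathbb P$, these are differential operators, depending smoothly on $(\Phi,U)$.

\subsection{Linearization}
\begin{lemma}\label{lin}
Let $(\dot\Phi,\dot U)$ be a variation with $\nb\cdot\dot U=0$. Set
\[
\xi=F^{-1}\dot\Phi,\qquad b=\nb\times(\xi\times\bB_0),\qquad u=\dot U+\nb\times(\xi\times U).
\]
Then the variation of $\cF$ is
\begin{align*}
\dot\cF_1&=F\big(\rd_t\xi+\kappa\nb\times(Gb)-\kappa u\big)+\xi\cdot\nb\cF_1,\\
\dot\cF_2&=\mathbb P\big[L(b,u)+(\nb\times\cF_2)\times\xi-(\nb\times Gu)\times F^{-1}\cF_1\big],
\end{align*}
where
\[
L(b,u)=\rd_t(Gu)+\kappa(\nb\times Gu)\times J+\kappa\,\Omega\times u-\kappa(\nb\times Gb)\times\bB_0-\kappa J\times b+\nu\cV u .
\]
\end{lemma}

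\begin{proof}
Write $\dot\Phi=\zeta\circ\Phi$. By \eqref{cartan}, the variations of the Eulerian fields satisfy $\dot\bB^{[2]}=b$ and $\dot\bu^{[2]}=u$. Also,
\[
\dot\bv\circ\Phi=(\rd_t\zeta+\bv\cdot\nb\zeta-\zeta\cdot\nb\bv)\circ\Phi=F\rd_t\xi .
\]
The first formula follows, since $\dot\cF_1=(\dot{\mathbf R}_1+\zeta\cdot\nb\mathbf R_1)\circ\Phi$. Next, \eqref{cartan} gives $\dot\cF_2=\mathbb P[\dot{\mathbf R}_2^{[1]}+(\nb\times\cF_2)\times\xi]$, where
\[
\dot{\mathbf R}_2=\rd_t\dot\bu+\dot\bom\times\bu+\bom\times\dot\bu-\dot\bJ\times\bB-\bJ\times\dot\bB+\nu\nb\times\dot\bom .
\]
Up to a gradient, $(\rd_t\dot\bu)^{[1]}=\rd_t(Gu)-(\dot\bom\times\bv)^{[1]}$. Now use $\bu-\bv=\bJ-\mathbf R_1$ and \eqref{pull}.
\end{proof}

The terms that contain $\cF$ are quadratic errors in the iteration, and we set them aside. Given $(f_1,f_2)$, we are led to solve
\begin{equation}\label{reduced}
\rd_t\xi+\kappa\nb\times(Gb)-\kappa u=F^{-1}f_1,\qquad\mathbb PL(b,u)=\mathbb Pf_2 .
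\end{equation}
Apply $G\nb\times(\cdot\times\bB_0)$ to the first equation. In the second, use
\[
\kappa(\nb\times Gu)\times J=\kappa J\cdot\nb(Gu)-\nb(\kappa J\cdot Gu)+(Gu)_i\nb(\kappa J^i),
\]
and absorb the gradient into a pressure $q$. We obtain a system for $X=(b,u)$:
\begin{equation}\label{sys}
G\rd_tX+\cP X+(0,\nu\cV u+\nb q)=f,\qquad\nb\cdot b=\nb\cdot u=0 .
\end{equation}
Here $f=(G\nb\times(F^{-1}f_1\times\bB_0),f_2)$, and
\[
\cP X=\Big(G\nb\times\big(\kappa(\nb\times Gb-u)\times\bB_0\big),\ -\kappa(\nb\times Gb)\times\bB_0+\kappa G\,J\cdot\nb u+\cdots\Big),
\]
where the dots are terms without derivatives of $X$.

\begin{lemma}\label{structure}
The operator $\cP+\cP^*$ is multiplication by a bounded matrix. Moreover,
\[
\cP=A^i\cD\rd_i+A_1^i\rd_i+A_0,\qquad A^i(b,u)=\big(\kappa G(e_i\times Gb),0\big).
\]
The matrices $A^i$ are antisymmetric. Each $A_1^i$ is a linear combination of the components of $\bB_0$ and $\nb\bB_0$, with coefficients that are smooth functions of $F$ and $\nb F$. The second component of $\cP X$ is of first order.
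\end{lemma}

\begin{proof}
Let $j=\nb\times Gb$ and $j'=\nb\times Gb'$. Apart from $\kappa G\,J\cdot\nb u$ and the dots, the terms of $\cP$ contribute
\[
\int\kappa\,\bB_0\cdot(j'\times j-j'\times u-u'\times j)
\]
to $\langle\cP X,X'\rangle$. This is antisymmetric in $X,X'$. The term $\kappa G\,J\cdot\nb u$ has symmetric coefficient matrices, so it is antisymmetric up to order zero. The form of $\cP$ follows from
\[
\nb\times(Z\times\bB_0)=\cD Z-Z\cdot\nb\bB_0-\bB_0\nb\cdot Z,\qquad\nb\cdot(\kappa j)=j\cdot\nb\kappa .\qedhere
\]
\end{proof}

\section{Weighted energy estimates for the linearized equations}\label{s3}

\subsection{Statement of the main proposition}
Let $0<T\le1$. Let $\cX^m$ be the space of functions in $H^m((-\infty,T]\times\R^3)$ that vanish for $t<0$, with norm $\|\cdot\|_m$, and let $\cX^\infty=\bigcap_m\cX^m$. The domain is a half-space, so the Sobolev, interpolation and Moser inequalities hold with constants independent of $T$.

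In this section, $(\Phi,U)=(\Phi^a,U^a)+V$ on $[0,T]\times\R^3$. We assume that $\nb_{t,x}\Phi^a$ and $U^a$ are uniformly smooth, that $V\in\cX^\infty$ with $\|V\|_{10}\le1$, and that $|D\Phi-I|\le\frac12$. Put
\[
g_m=1+\|V\|_{m+10}.
\]
The $C^{m+3}$ norms of $G$, $A^i$, $A_0$, the coefficients in $A^i_1$ and the coefficients of $\cV$ are $O(g_m)$. Each implicit constant below depends only on the number of derivatives under consideration, on a size of the data of finite order, and on finitely many norms of $(\Phi^a,U^a)$.

\begin{proposition}\label{main}
Let $f=(G\nb\times f',f'')$ with $f',f''\in\cX^\infty$. Then \eqref{sys} has a solution $X\in\cX^\infty$ such that, for every $m\ge0$ and $N=\lceil3m/2\rceil$,
\[
\|X\|_m\lesssim\|f\|_N+g_N\|f\|_0 .
\]
\end{proposition}

\subsection{Regularization and weights}
For any vector field $Z\in H^1$,
\begin{equation}\label{dc0}
\|\nb Z\|\lesssim\|\nb\times GZ\|+\|\nb\cdot Z\|+\|Z\| .
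\end{equation}
This follows from the positivity of $G$ and the identity
\[
\langle\nb(GZ),\nb Z\rangle=\langle\nb\times GZ,\nb\times Z\rangle+\langle\nb\cdot GZ,\nb\cdot Z\rangle .
\]

For $0<\epsilon\le1$, let $\cN=\operatorname{diag}(\epsilon,\nu+\epsilon)$, acting on $(b,u)$. Consider
\begin{equation}\label{reg}
G\rd_tX+\cP X+\cN\cV X+(0,\nb q)=f,\qquad\nb\cdot b=\nb\cdot u=0 .
\end{equation}
By \eqref{dc0} and Lemma~\ref{structure}, $\cP+\cN\cV$ satisfies G{\aa}rding's inequality on divergence-free pairs. So \eqref{reg} is a parabolic system of Stokes type. The standard variational theory gives a divergence-free solution with a pressure gradient in each component. Difference quotients, first in time and then in space, show that it lies in $\cX^\infty$. The gradient $\nb q_1$ in the first component vanishes. Indeed, $G^{-1}$ times every other term there is divergence-free, so $\nb\cdot(G^{-1}\nb q_1)=0$.

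It suffices to prove the estimate of Proposition~\ref{main} for this solution, uniformly in $\epsilon$. A weak limit as $\epsilon\to0$ then solves \eqref{sys}.

Define $\rho=(\Pi^2+\epsilon^4)^{1/8}$. We claim that
\begin{equation}\label{rho}
\begin{gathered}
\sqrt\epsilon\le\rho\lesssim1,\qquad\cD\rho=0,\qquad|\nb\rho|\lesssim1,\\
|\nb\Pi|\lesssim\rho^{-1}|\Pi|+\epsilon\rho,\qquad|\nb^m\Pi|+|\nb^m\bB_0|\lesssim\rho^{(4-m)_+}.
\end{gathered}
\end{equation}
The first line follows from (A1) and (A2). For the bound on $\nb\Pi$, treat the cases $|\Pi|\ge\epsilon^2$ and $|\Pi|<\epsilon^2$ separately. For the last bound, note that $|\Pi|\lesssim\rho(x)^4$ on the ball of radius $\rho(x)$ about $x$, because $\rho$ is Lipschitz. Since $\nb^4\Pi$ is bounded, the cubic Taylor polynomial of $\Pi$ at $x$ obeys the same bound on that ball. This controls its coefficients.

Applying \eqref{dc0} to $\rho^aZ$, for an integer $a\ge0$, gives
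\begin{equation}\label{dc}
\|\rho^a\nb Z\|\lesssim\|\rho^a\nb\times GZ\|+\|\rho^a\nb\cdot Z\|+\|\rho^{a'}Z\|,\qquad a':=(a-1)_+ .
\end{equation}

We assign to the operator $\rho^a\rd_t^j\nb^k$ the order
\[
\ord(a,j,k)=j+k+\big\lceil\tfrac12(k-a)_+\big\rceil .
\]
Define
\[
E_N(t)=\sum\|\rho^a\rd_t^j\nb^kX\|,\qquad D_N(t)=\sum\|\cN^{1/2}\rho^a\rd_t^j\nb^{k+1}X\| ,
\]
where the sums run over $0\le a\le k$ and $\ord(a,j,k)\le N$. As $\rho$ is bounded, these also control the terms with $a>k$. Fix $N$ and put
\[
\Lambda_N(t)=\sum_{n<N}g_{N-n}(E_n+D_n)+\sum_{j+k\le N}\|\rd_t^j\nb^kf\| .
\]
We call a term \emph{acceptable} if its $L^2$ norm is $O(E_N+\Lambda_N)$.

\begin{lemma}\label{leib}
Let $0\le a\le k$ and $o=\ord(a,j,k)$. Expand $\rho^a\rd_t^j\nb^k(G\rd_t+\cP)X$ by the Leibniz rule, and consider a term in which $n\ge0$ derivatives fall on the coefficient. If it comes from $A^i\cD\rd_i$ and $a=k$, its norm is $O(g_{(n-3)_+}E_{o+2-n})$. In every other case its norm is $O(g_{(n-3)_+}E_{o+1-n})$.
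\end{lemma}

\begin{proof}
The claim is immediate for $G\rd_t$ and $A_0$. Consider the part of $\cP$ of differential order $r\in\{1,2\}$. Suppose that $n_x$ of the $n$ derivatives are spatial. By \eqref{rho} and Lemma~\ref{structure}, the term is bounded pointwise by a multiple of
\[
g_{(n-3)_+}\,\rho^{a+(r+2-n_x)_+}\,|\rd_t^{j-n+n_x}\nb^{k+r-n_x}X| .
\]
The number of spatial derivatives exceeds the power of $\rho$ by at most $k-a-2$. So the order is at most $o+r-n$ if $a=k$, and at most $o+r-n-1$ if $a<k$.
\end{proof}

\subsection{Recovering a derivative along the magnetic field}
\begin{lemma}\label{ell}
If $j+k\le N-1$, then
\[
\|\rho^k\cD\nb^{k+1}\rd_t^jb\|\lesssim E_N+D_N+\Lambda_N .
\]
\end{lemma}

\begin{proof}
Let $\beta=\rd^\alpha b$, where $\rd^\alpha$ is a component of $\rd_t^j\nb^k$. The function $\rho^{k+3}\nb\beta$ has order at most $N$, so it is acceptable. By \eqref{rho} and $\nb\cdot\beta=0$, each of
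\[
\rho^{-1}\cD\beta,\qquad\nb\cdot(\cD\beta),\qquad\nb(\cD\beta)-\cD\nb\beta,\qquad\kappa G\nb\times(G\cD\beta)-\kappa G(e_i\times G\cD\rd_i\beta)
\]
is $O(\rho^3|\nb\beta|)$. By \eqref{dc} with $Z=\cD\beta$, it therefore suffices to bound $\rho^kA^i\cD\rd_i\rd^\alpha X$.

Apply $\rho^k\rd^\alpha$ to the first component of \eqref{reg} and solve for this term. By Lemma~\ref{leib} with $o\le N-1$, all other terms coming from $G\rd_t+\cP$ are acceptable. So is the source. Finally, $\epsilon\rho^k\le\sqrt\epsilon\,\rho^{k+1}$ and $\ord(k+1,j,k+1)\le N$. Hence $\|\epsilon\rho^k\rd^\alpha\cV b\|\lesssim E_N+D_N+\Lambda_N$.
\end{proof}

\subsection{Proof of Proposition~\ref{main}}
Fix $0\le a\le k$ and $j$ with $\ord(a,j,k)\le N$. For $I=(i_1,\dots,i_k)$, set
\[
Z_I=\rd_t^j\rd_{i_1}\cdots\rd_{i_k}X,\qquad w^{IL}=\rho^{2a}h^{i_1l_1}\cdots h^{i_kl_k},\qquad Q=\langle w^{IL}GZ_I,Z_L\rangle .
\]
Then $Q\simeq\|\rho^aZ\|^2$ and $|\nb w|\lesssim\rho^{a+a'}$. If $k=0$, then $w=1$. We apply $\rd_t^j\rd_I$ to \eqref{reg} and pair the result with $w^{IL}Z_L$. Our aim is to bound every error term by
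\begin{equation}\label{err}
C(E_N+\Lambda_N)(E_N+D_N+\Lambda_N).
\end{equation}

\step{Step 1: the commutators}
Let $Y_m=h_{ml}Y^l$ and $\Theta_m^i=\Pi(\rd_mK^i+Y_mK^i)$. Then
\begin{equation}\label{theta}
\rd_m\bB_0^i=\Theta^i_m+(\rd_m\Pi-\Pi Y_m)K^i,\qquad\cD h^{il}=h^{ml}\Theta^i_m+h^{im}\Theta^l_m .
\end{equation}
The second identity is (A3) multiplied by $\Pi$. Also, $|\Theta|\lesssim\rho^4$ and $|\nb\Theta|\lesssim\rho^3$. Let $\Theta$ act on tensors as a derivation:
\[
\Theta_I^MZ_M=\sum_{p=1}^k\Theta^m_{i_p}Z_{i_1\dots m\dots i_k},\qquad\text{with $m$ in the $p$-th place}.
\]
Since $\cD\rho=0$, \eqref{theta} gives
\begin{equation}\label{Dw}
\cD w^{ML}=w^{IL}\Theta_I^M+w^{MI}\Theta_I^L .
\end{equation}

By Lemma~\ref{leib}, the only commutator terms that may fail to be acceptable are those in which exactly one derivative falls on the coefficient of $A^i\cD\rd_i$. Using the first identity in \eqref{theta}, we find
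\begin{equation}\label{comm}
\rd_t^j\rd_I(G\rd_t+\cP)X=(G\rd_t+\cP)Z_I+\Theta_I^MA^i\rd_iZ_M+R_I+R_I' .
\end{equation}
Here $\rho^aR'$ is acceptable, and
\[
|R|\lesssim|\cD\nb^{k+1}\rd_t^{j-1}b|+|\cD\nb^k\rd_t^jb|+|\nb\Pi|\,|(K\cdot\nb)\nb^k\rd_t^jb| .
\]
The first term is present only if $j\ge1$, and the other two only if $k\ge1$.

\step{Step 2: the cancellation}
As $\cP+\cP^*$ has order zero and $w^{IL}$ is symmetric,
\[
\langle w^{IL}\cP Z_I,Z_L\rangle=-\tfrac12\langle[\cP,w^{IL}]Z_I,Z_L\rangle+O(Q).
\]
Moreover,
\[
[\cP,w]=(\cD w)A^i\rd_i+(\rd_iw)A^i\cD+(\cD\rd_iw)A^i+(\rd_iw)A^i_1 .
\]
The last two terms are $O(\rho^{2a})$. For the first of them, use $\cD\rd_iw=\rd_i\cD w-\rd_i\bB_0\cdot\nb w$ and \eqref{Dw}. The term $(\rd_iw)A^i\cD$ vanishes if $k=0$. Otherwise it contributes $O(\|\rho^{a'}\cD\nb^k\rd_t^jb\|\,Q^{1/2})$.

By \eqref{Dw}, the contributions of $(\cD w)A^i\rd_i$ and of the $\Theta$ term in \eqref{comm} add up to
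\[
\langle S^{ML}A^i\rd_iZ_M,Z_L\rangle,\qquad S^{ML}=\tfrac12\big(w^{IL}\Theta^M_I-w^{MI}\Theta^L_I\big).
\]
Both $S$ and $A^i$ are antisymmetric, so $S\otimes A^i$ is symmetric. Since $|\nb(SA^i)|\lesssim\rho^{2a}$, an integration by parts bounds this expression by $O(Q)$.

\step{Step 3: the remaining second order terms}
We claim that $\rho^aR$, and $\rho^{a'}\cD\nb^k\rd_t^jb$ when $k\ge1$, have norm $O(E_N+D_N+\Lambda_N)$.

If $a<k$, these terms are bounded by
\[
\rho^{a+4}|\nb^{k+2}\rd_t^{j-1}b|+\rho^{a+3}|\nb^{k+1}\rd_t^jb| .
\]
Both summands have order at most $N$. If $a=k$, the bound on $\nb\Pi$ in \eqref{rho} shows that they are bounded by
\[
\rho^k|\cD\nb^{k+1}\rd_t^{j-1}b|+\rho^{k-1}|\cD\nb^k\rd_t^jb|+\epsilon\rho^{k+1}|\nb^{k+1}\rd_t^jb| .
\]
Lemma~\ref{ell} controls the first two summands, and $D_N$ controls the third. This proves the claim. So $G\rd_t+\cP$ contributes $\frac12\frac{d}{dt}Q$, up to errors of size \eqref{err}.

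\step{Step 4: the dissipation}
First note that
\begin{equation}\label{lowdiss}
\cN^{1/2}\rho^{a'}Z\quad\text{is acceptable}.
\end{equation}
If $a=0$, it is controlled by $E_N$. If $a\ge1$, it is controlled by $D_{N-1}$, because $\ord(a-1,j,k-1)\le N-1$. Integrate by parts and use \eqref{dc}, recalling that $Z_I$ is divergence-free. This gives
\[
\langle w^{IL}\cN\cV Z_I,Z_L\rangle\ge c\|\cN^{1/2}\rho^a\nb Z\|^2-C\|\cN^{1/2}\rho^{a'}Z\|^2 .
\]

For the commutator, write $\cV=\rd_i\cV^i+\cV^0$, where $\cV^i$ and $\cV^0$ are first order operators. Consider a term of $\cN^{1/2}\rho^a[\rd_t^j\rd_I,\cV^i]X$ with $n\ge1$ derivatives on the coefficient. Its norm is $O(g_{(n-3)_+}(D_{N-n}+E_{N-n}))$, so it is acceptable. The same is true for $\cV^0$. After integrating $\rd_i$ by parts and using \eqref{lowdiss}, the commutator contributes at most \eqref{err}.

\step{Step 5: the pressure}
If $k=0$, the pressure does not contribute. If $k\ge1$, integration by parts bounds its contribution by
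\[
C\int\rho^{a+a'}\,|\rd_t^j\nb^{k-1}(\nb q)|\,|\rd_t^j\nb^ku| .
\]
We substitute for $\nb q$ from the second component of \eqref{reg}. We have $\ord(a',j,k-1)\le N-1$, and $A^i$ does not appear in that component. By Lemma~\ref{leib}, the inviscid terms and the source are therefore acceptable after multiplication by $\rho^{a'}$. The viscous term contributes at most
\[
C\|(\nu+\epsilon)^{1/2}\rho^a\rd_t^j\nb^{k-1}\cV u\|\,\|\cN^{1/2}\rho^{a'}Z\| .
\]
The first factor is $O(E_N+D_N+\Lambda_N)$. By \eqref{lowdiss}, the product is bounded by \eqref{err}.

\step{Step 6: conclusion}
Sum over $(a,j,k)$ and absorb $D_N$ by Young's inequality. We obtain a quantity $\mathcal Q_N\simeq E_N^2$, vanishing at $t=0$, with
\[
\frac d{dt}\mathcal Q_N+cD_N^2\lesssim\mathcal Q_N+\Lambda_N^2 .
\]
Let $e_N=\|E_N+D_N\|_{L^2(0,T)}$. By Gr\"onwall's inequality,
\[
e_N\lesssim\|f\|_N+\sum_{n<N}g_{N-n}e_n .
\]
Interpolation gives $g_n\lesssim g_N^{n/N}$ and $\|f\|_n\lesssim\|f\|_0^{1-n/N}\|f\|_N^{n/N}$. Induction on $N$ then yields $e_N\lesssim\|f\|_N+g_N\|f\|_0$. Finally, $\ord(0,j,k)\le\lceil3m/2\rceil$ whenever $j+k\le m$. This proves the proposition. \qed

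\section{Proof of the wellposedness result}\label{s4}

\subsection{An approximate solution}
Let $\bar\Phi$ be the flow of $-\nb\times\bar\bB$, so that $\bar\Phi=\id$ when $\bar\bB=0$. For \eqref{emhd}, $\cF_1(\bar\Phi)$ is affine in $\bB_0$, and it vanishes when $\bB_0$ is replaced by $\bar\bB(0)$. Thus, for either system, $\cF(\Phi,U)\in H^\infty$ whenever $(\Phi-\bar\Phi,U)\in H^\infty$.

We impose $(\Phi,U)(0)=(\id,\bu_0)$. Since $G(0)=I$, the equations \eqref{F} determine the Taylor coefficients $V^{(n)}$ of $(\Phi-\bar\Phi,U)$ at $t=0$ recursively. These lie in $H^\infty$, and their second components are divergence-free. Following Borel, set
\[
(\Phi^a-\bar\Phi,U^a)=\sum_{n\ge0}\eta(\lambda_nt)\frac{t^n}{n!}V^{(n)},
\]
where $\eta\in C_c^\infty(\R)$ equals $1$ near $0$. We take $\lambda_n=1$ for $n\le n_0$, where $n_0$ is a large absolute integer. For $n>n_0$, we take $\lambda_n$ so large that the $n$-th term has $H^{n-1}(\R^4)$ norm at most $2^{-n}$.

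Then $\cF(\Phi^a,U^a)$ vanishes to infinite order at $t=0$. Every Sobolev norm of the sum is bounded in terms of the sizes of the data. Its $H^{n_0}$ norm is bounded in terms of a size of one fixed order. We choose $T\le1$ so small that $|D\Phi^a-I|\le\frac14$ on $[0,T]$.

\subsection{Existence}
Let $d$ be a large absolute integer and $c$ a small absolute constant. Consider $V\in\cX^\infty$ with divergence-free second component and $\|V\|_d\le c$. Define
\[
\cR(V)=\mathbf 1_{t\ge0}\,\cF\big((\Phi^a,U^a)+V\big)\in\cX^\infty .
\]
Apply Proposition~\ref{main} with $(f_1,f_2)=\cR(V)$ to obtain $(b,u)$. Define $\xi\in\cX^\infty$ by integrating the first equation of \eqref{reduced} in time. Then $\nb\times(\xi\times\bB_0)$ and $b$ have the same time derivative and vanish for $t<0$, so they are equal. Set
\[
W=W(V)=\big(F\xi,\ u-\nb\times(\xi\times U)\big).
\]
Its second component is divergence-free.

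Forming $\cR(V)$, $f$ and $W$ costs a fixed number of derivatives at each step. So for $d$ large enough, Proposition~\ref{main} and the Moser inequalities give
\begin{align}
\|\cR(V)\|_m+\|W\|_m&\le C_m\big(1+\|V\|_{3m/2+d}\big)\qquad(m\text{ even}),\label{N1}\\
\|W\|_0&\le C_0\|\cR(V)\|_d .\label{N2}
\end{align}
By Lemma~\ref{lin} and \eqref{reduced},
\[
\|D\cR(V)W-\cR(V)\|_0\lesssim\|W\|_d\|\cR(V)\|_d .
\]
Hence, whenever $V-V'$ also lies in the domain of $\cR$, Taylor's formula gives
\begin{equation}\label{N3}
\|\cR(V-V')\|_0\le C_0\big(\|V'-W\|_d+\|V'\|_d^2+\|W\|_d\|\cR(V)\|_d\big).
\end{equation}

The constants do not depend on $T$. If $n_0$ is large enough, those with $m\le200d$ depend only on a size of some absolute order $s_0$. Moreover, $\|\cR(0)\|_0\lesssim T^{1/2}$. By Lemma~\ref{NM} below, for some $T>0$ depending only on that size, there is $V\in\cX^\infty$ with $\cR(V)=0$. All its norms are bounded in terms of the sizes of the data.

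By Section~\ref{s2}, the corresponding $(\bu,\bB)$ is a solution. We have
\[
\bu\circ\Phi=\kappa FU,\qquad\bB\circ\Phi=\kappa F\bB_0,\qquad\bar\bB\circ\bar\Phi=D\bar\Phi\,\bar\bB(0).
\]
Since $\Phi-\bar\Phi\in H^\infty$, it follows that $(\bu,\bB-\bar\bB)\in C([0,T];H^\infty)$. The velocity $\bv=\bu-\bJ$ is divergence-free, so $\Phi$ preserves volume. Hence $\bB(t)=\Phi(t)_*\bB_0$ is admissible.

\subsection{Uniqueness, continuity and continuation}
Uniqueness follows from \eqref{diff}. On a family of data with bounded sizes, the solutions exist on a common interval and are bounded in every $H^m$. By \eqref{diff}, they depend continuously on the data in $L^2$. Interpolation gives part (2).

Suppose that $\|(\bu,\bB-\bar\bB)(t)\|_{H^{s_0+5}}$ is bounded on a finite interval $[0,T^*)$. Then $\bv$ is bounded in $C^{s_0+2}$, so $D\Phi$ and $D(\Phi^{-1})$ are bounded in $C^{s_0+1}$. Pushing forward $\Pi,K,Y,h$, we see that the size of order $s_0$ of $(\bu,\bB)(t)$ stays bounded. Restarting from a time close to $T^*$ proves part (3). This completes the proof of Theorem~\ref{A}. \qed

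\section{Proof of the blow-up results}\label{s5}

In the first three subsections, constants depend only on $\gamma$.

\subsection{The support and the virial identity}
To treat both systems at once, we rescale \eqref{hall}. We measure length in units of $\ell$, time in units of $\ell^2/A$, and $(\bu,\bB)$ in units of $A$. The data become $(\bu_0,\bB_0)$, the energy is still nonincreasing, and
\begin{equation}\label{scaled}
\rd_t\bB=\nb\times\big((\ell\bu-\bJ)\times\bB\big).
\end{equation}
The case $\ell=0$ is \eqref{emhd}. For an $H^4$ solution, both $\ell\bu-\bJ$ and $\ell\bu$ are $C^1$ in space. Let $\Phi$ and $\Psi$ be their respective flows.

By \eqref{frozen}, $\bB(t)$ vanishes on the open set $\Phi(t)(\R^3\setminus\supp\bB_0)$, and therefore so does $\bJ$. Thus the two flows agree outside $\supp\bB_0$, and
\begin{equation}\label{support}
\Phi(t)(N_\sigma)=\Psi(t)(N_\sigma),\qquad\supp\bB(t)\subset\Psi(t)(N_\sigma).
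\end{equation}

For $\varphi\in C_c^\infty(\R^3;\R^3)$, write $M_\varphi=\nb(\nb\times\varphi)$. Since $\bJ\times\bB=\nb\cdot(\bB\otimes\bB)-\frac12\nb|\bB|^2$, equation \eqref{scaled} gives
\begin{equation}\label{virial}
\frac d{dt}\int\bB\cdot\varphi=\int M_\varphi:(\bB\otimes\bB)+\ell\int(\bu\times\bB)\cdot\nb\times\varphi .
\end{equation}

We need a test field whose curl stretches $\gamma$. Near $\gamma$, let
\[
\tau=\gamma'(s),\qquad\mathbf n=x-\gamma(s),\qquad\mathbf a=\gamma(s)-\tfrac12\big(\gamma(s)\cdot\tau\big)\tau .
\]
Fix $\bw\in C_c^\infty$ equal to $\mathbf a\times\mathbf n$ near $\gamma$. On $\gamma$ we have $\mathbf n=0$ and $\nb\mathbf n=I-\tau\otimes\tau$. Therefore, on $\gamma$,
\[
\nb\times\bw=\mathbf a\,\nb\cdot\mathbf n-\mathbf a\cdot\nb\mathbf n=\mathbf a+(\mathbf a\cdot\tau)\tau=\gamma(s).
\]
Differentiating in $s$ gives $M_\bw:(\tau\otimes\tau)=1$ on $\gamma$. Hence, for small $\sigma$, we have on $N_\sigma$
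\begin{equation}\label{geom}
M_\bw:(\bE\otimes\bE)=1+O(\sigma),\qquad|\bE|=1+O(\sigma),\qquad|\bw|\lesssim\sigma,\qquad\nb\times\bE=0 .
\end{equation}
Also, $|N_\sigma|\simeq\sigma^2$. We will choose $\delta$ small, and then $\sigma_0\le\delta^2$.

\subsection{Proof of Theorem~\ref{B} for \eqref{emhd}}
Here $\Psi=\id$. Let $\Pi_t=\Pi\circ\Phi(t)^{-1}$. By \eqref{support}, $\bB(t)$ and $\Pi_t$ are supported in $N_\sigma$. We have $\bB\cdot\nb\Pi_t=0$, so $\Pi_t\bB$ is divergence-free and
\[
\rd_t(\Pi_t\bB)=\nb\times(\bv\times\Pi_t\bB).
\]
As $\nb\times\bE=0$ on $N_\sigma$, the integral $\int\Pi_t\bB\cdot\bE$ is conserved. So are $\|\bB\|$ and $\|\Pi_t\|$. Expanding the square and using \eqref{geom}, we get
\[
\|\bB(t)-\Pi_t\bE\|^2\le\|\bB_0-\Pi\bE\|^2+C\sigma\|\Pi\|^2\le C\delta^2\|\Pi\|^2 .
\]
By \eqref{virial} and \eqref{geom},
\[
\frac d{dt}\int\bB\cdot\bw\ge(1-C\delta)\|\Pi\|^2\ge\tfrac12\|\Pi\|^2 .
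\]
On the other hand,
\[
\Big|\int\bB\cdot\bw\Big|\le C\sigma|N_\sigma|^{1/2}\|\bB_0\|\le C\sigma^2\|\bB_0\| .
\]
Since $\|\Pi\|\simeq\|\bB_0\|$, we conclude that $T\le C\sigma^2/\|\bB_0\|$. \qed

\subsection{Proof of Theorem~\ref{B} for \eqref{hall}}
We work in the rescaled variables, for $t\le\min(T,1)$. By the energy inequality, $\|\bu\|+\|\bB\|\lesssim\sigma$.

\step{(i) Little of the field leaves the tube}
As $\Psi$ preserves volume, $\|\Psi(t)-\id\|\le\ell\int_0^t\|\bu\|\lesssim\ell$. A point of $N_\sigma$ that leaves $N_\sigma$ either starts within $\lambda$ of its boundary or moves by at least $\lambda$. Taking $\lambda=\ell^{2/3}$, we obtain
\[
|\Psi(t)(N_\sigma)\setminus N_\sigma|\lesssim\lambda+\ell^2\lambda^{-2}\lesssim\ell^{2/3}.
\]
By \eqref{support} and the Cauchy--Schwarz inequality,
\begin{equation}\label{leak}
\int_{\R^3\setminus N_\sigma}|\bB|\lesssim\ell^{1/3}\le\sigma^3 .
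\end{equation}

\step{(ii) The field stays tangent to the tube}
Let $\mathbf H=\mathbf 1_{N_\sigma}\bE$ and $y(t)=\|\bB(t)-\mathbf H\|^2$. The matrix $M_\bE$ vanishes on $N_\sigma$, and $\bB=\bB-\mathbf H$ elsewhere. So \eqref{virial} gives
\[
\Big|\frac d{dt}\int\bB\cdot\bE\Big|\lesssim y+\ell .
\]
Together with \eqref{leak}, this yields
\[
\int\bB(t)\cdot\mathbf H\ge\int\bB_0\cdot\mathbf H-C\int_0^ty-C\sigma^3 .
\]
By the energy inequality,
\[
y(t)\le\|\bB_0-\mathbf H\|^2+\|\bu_0\|^2+C\int_0^ty+C\sigma^3 .
\]
As $\sigma\le\delta^2$, Gr\"onwall's inequality gives $y\le C\delta^2\sigma^2$.

\step{(iii) Conclusion}
By \eqref{virial} and \eqref{geom}, for $\delta$ small,
\[
\frac d{dt}\int\bB\cdot\bw\ge(1-C\sigma)|N_\sigma|-C\delta\sigma^2-C\ell\ge c\sigma^2 .
\]
By \eqref{geom} and \eqref{leak}, $|\int\bB\cdot\bw|\le C\sigma^3$. Thus $\min(T,1)\le C\sigma$. If $C\sigma_0<1$, it follows that $T\le C\sigma$. Undoing the scaling gives the theorem. \qed

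\subsection{Proof of Theorem~\ref{D}}
\step{(i) The background}
Let $k_0=\rd_\theta+\rd_z$, which is a Euclidean Killing field. We have $|k_0|^2=1+r^2$ and $(\nb\times k_0)\times k_0=-\nb|k_0|^2$. If $k_0\cdot\nb\bar\Pi=0$, then the field $\bar\bB=\bar\Pi k_0$ is divergence-free and
\[
(\nb\times\bar\bB)\times\bar\bB=-\tfrac12\nb\big(|k_0|^2\bar\Pi^2\big)-\bar\Pi^2\,r\nb r .
\]
Since $\rd_\theta\bar\Pi=-\rd_z\bar\Pi$, the curl of this expression is $-\rd_z(\bar\Pi^2)k_0$. So \eqref{helix} defines a solution of \eqref{emhd}.

For $r\notin(1,2)$ the solution is stationary. By the method of characteristics, $\bar\Pi$ is positive, periodic in $z$ and smooth for $t<5$, with
\begin{equation}\label{shock}
\max\rd_z\bar\Pi(t)=\frac1{2(5-t)} .
\end{equation}

\step{(ii) Admissibility}
Write $\bB_0=\mu k$ with $\mu=\bB_0^z>0$. Then $k^z=1$, and $k=k_0$ outside some cylinder $\{r\le R,\ |z|\le R\}$. Let $\phi_s$ and $\phi^0_s$ be the flows of $k$ and $k_0$, and let
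\[
\psi=\lim_{s\to\infty}\phi_s\circ\phi^0_{-s}.
\]
On each compact set, the limit is attained at a finite $s$. So $\psi$ is a diffeomorphism with $\psi_*k_0=k$. It is the identity outside $\{r\le R,\ z\ge-R\}$. On $\{z\ge R\}$ it commutes with the isometries $\phi_s^0$ for $s\ge0$. Therefore $D\psi$ and $D(\psi^{-1})$ are uniformly smooth.

Let $h$ be the push-forward of the Euclidean metric by $\psi$. Then $\cL_kh=0$. Both $\bB_0$ and $\nb\log\mu$ are uniformly smooth. By \eqref{timechange}, $\bB_0$ is admissible with $\Pi=1$ and $K=\bB_0$. All these bounds are uniform along a convergent sequence of perturbations $b_0$.

\step{(iii) Breakdown}
Apply Theorem~\ref{A} with each $\bar T<5$. If the solution does not reach every time $t<5$, its $H^{s_0+5}$ distance from $\bar\bB$ is unbounded, by part (3) of that theorem. Otherwise, $\nb(\bB-\bar\bB)(t)$ tends to zero as $|z|\to\infty$, for each $t<5$. Since $\bar\bB^z=\bar\Pi$ is periodic in $z$, \eqref{shock} gives
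\[
\|\nb\bB(t)\|_{L^\infty}\ge\frac1{2(5-t)} .
\]
In both cases the solution breaks down by time $5$. \qed

\appendix
\section{A Nash--Moser scheme with proportional loss}\label{app}

Take a Schwartz function on $\R^4$ that is supported in $\{t\ge0\}$, has integral $1$, and has all higher moments equal to zero. Let $S_\theta$ be convolution with its $L^1$-normalized rescaling to length $\theta^{-1}$. Then $S_\theta$ acts on $\cX^m$ and preserves divergence-free fields. For $m'\ge m$ and $\theta\ge1$, it satisfies, uniformly in $T$,
\[
\|S_\theta W\|_{m'}\lesssim\theta^{m'-m}\|W\|_m,\qquad\|(1-S_\theta)W\|_m\lesssim\theta^{m-m'}\|W\|_{m'} .
\]

\begin{lemma}\label{NM}
Let $\cR$ and $W$ be as in Section~\ref{s4}, satisfying \eqref{N1}--\eqref{N3} for $\|V\|_d\le c$. Suppose that $\|\cR(0)\|_0$ is small in terms of $c$, $d$ and the constants $C_m$ with $m\le200d$. Then $\cR(V)=0$ for some $V\in\cX^\infty$. Each norm of $V$ is bounded in terms of $c$, $d$ and finitely many of the $C_m$.
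\end{lemma}

\begin{proof}
Let $\theta_0$ be large and $\theta_{n+1}=\theta_n^{7/4}$. Set
\[
V_0=0,\qquad W_n=W(V_n),\qquad V_{n+1}=V_n-S_{\theta_n}W_n,\qquad r_n=\|\cR(V_n)\|_0 .
\]
The following estimates hold for as long as the iterates satisfy $\|V_n\|_d\le c$.

\step{High norms}
Let $m\ge200d$ be even and $M_n=1+\|V_n\|_{3m/2+d}$. By \eqref{N1},
\[
M_{n+1}\le C\theta_n^{m/2+d}M_n .
\]
We have $\frac m2+d+0.7m<\frac74(0.7m)$. It follows that
\begin{equation}\label{high}
M_n\le C'_m\theta_n^{0.7m}.
\end{equation}
For $m=200d$ and $\theta_0$ large, we may take $C'_m=1$.

\step{Low norms}
Suppose that $r_n\lesssim\theta_n^{-\alpha}$, where $20d\le\alpha\le m/10$. Interpolating with \eqref{N1} and \eqref{high} gives $\|\cR(V_n)\|_d\lesssim\theta_n^{-\alpha+0.8d}$. By \eqref{N2} and a second interpolation,
\begin{equation}\label{low}
\|W_n\|_d\lesssim\theta_n^{-\alpha+2d}.
\end{equation}
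Also,
\[
\|(1-S_{\theta_n})W_n\|_d\lesssim\theta_n^{d-0.3m}\le\theta_n^{-2\alpha}.
\]
Hence \eqref{N3} gives
\begin{equation}\label{gain}
r_{n+1}\lesssim\theta_n^{-2\alpha+4d}\le\theta_{n+1}^{-\alpha-4d/7}.
\end{equation}

\step{Convergence}
First take $\alpha=20d$ and $m=200d$. Choose $\theta_0$ large, and assume that $r_0\le\theta_0^{-20d}$. By induction, \eqref{gain} gives $r_n\le\theta_n^{-20d}$, and \eqref{low} gives
\[
\|V_{n+1}\|_d\lesssim\sum_i\theta_i^{-18d}\ll c .
\]
So the iteration is defined for all $n$.

Now apply \eqref{gain} repeatedly, with larger and larger $\alpha$ and $m$. This shows that $r_n$, and hence $\|W_n\|_d$, decays faster than every power of $\theta_n$. By \eqref{N1}, \eqref{high} and interpolation, the same is true of every norm of $W_n$. Therefore $V_n$ converges in $\cX^\infty$, with the stated bounds, to a zero of $\cR$.
\end{proof}

\begin{thebibliography}{99}
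\bibitem{CDL} D. Chae, P. Degond and J.-G. Liu, Well-posedness for Hall-magnetohydrodynamics, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 31 (2014), 555--565.
\bibitem{CWW} D. Chae, R. Wan and J. Wu, Local well-posedness for the Hall-MHD equations with fractional magnetic diffusion, \emph{J. Math. Fluid Mech.} 17 (2015).
\bibitem{CW} D. Chae and S. Weng, Singularity formation for the incompressible Hall-MHD equations without resistivity, arXiv:1312.5519.
\bibitem{CF} S. Chandrasekhar and E. Fermi, Problems of gravitational stability in the presence of a magnetic field, \emph{Astrophys. J.} 118 (1953).
\bibitem{CS} D. Coutand and S. Shkoller, Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum, \emph{Arch. Ration. Mech. Anal.} 206 (2012).
\bibitem{Dai} M. Dai, Blowup for the forced electron MHD, arXiv:2503.14777.
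\bibitem{GHM} P. Germain, B. Harrop-Griffiths and J. Marzuola, Existence and uniqueness of solutions for a quasilinear KdV equation with degenerate dispersion, arXiv:1801.00420.
\bibitem{Ham} R. S. Hamilton, The inverse function theorem of Nash and Moser, \emph{Bull. Amer. Math. Soc.} 7 (1982).
\bibitem{JKL} E. Jeong, J. Kim and J. Lee, Local well-posedness and blow-up for the solutions to the axisymmetric inviscid Hall-MHD equations, \emph{Adv. Math. Phys.} (2018).
\bibitem{JO1} I.-J. Jeong and S.-J. Oh, On the Cauchy problem for the Hall and electron magnetohydrodynamic equations without resistivity I: illposedness near degenerate stationary solutions, arXiv:1902.02025.
\bibitem{JO2} I.-J. Jeong and S.-J. Oh, Wellposedness of the electron MHD without resistivity for large perturbations of the uniform magnetic field, arXiv:2402.06278.
\bibitem{JO3} I.-J. Jeong and S.-J. Oh, On illposedness of the Hall and electron magnetohydrodynamic equations without resistivity on the whole space, arXiv:2404.13790.
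\bibitem{Lig} M. J. Lighthill, Studies on magneto-hydrodynamic waves and other anisotropic wave motions, \emph{Philos. Trans. Roy. Soc. London Ser. A} 252 (1960).
\bibitem{Lin} H. Lindblad, Well-posedness for the motion of an incompressible liquid with free surface boundary, \emph{Ann. of Math.} 162 (2005).
\bibitem{LZ} S. {\L}ojasiewicz, Jr. and E. Zehnder, An inverse function theorem in Fr\'echet-spaces, \emph{J. Funct. Anal.} 33 (1979).
\bibitem{MUK} T. Makino, S. Ukai and S. Kawashima, Sur la solution \`a support compact de l'\'equation d'Euler compressible, \emph{Japan J. Appl. Math.} 3 (1986).
\bibitem{Rub} V. P. Ruban, Current-sheet formation in incompressible electron magnetohydrodynamics, arXiv:physics/0110023.
\bibitem{Sid} T. C. Sideris, Formation of singularities in three-dimensional compressible fluids, \emph{Comm. Math. Phys.} 101 (1985).
\end{thebibliography}

\end{document}
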